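# The genus of curves on threefolds of Picard number one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth complex projective threefold of Picard number one and degree $n$. By applying the Castelnuovo–Harris analysis to Frobenius thickenings, we prove that the geometric genus of every integral curve $C$ of degree $d$ on $X$ satisfies $2g-2\le K_X\cdot C+d^2/n+d$. If $X$ is Calabi–Yau, the same bound holds for the arithmetic genus of every integral curve. It also holds for every one-dimensional subscheme, unless $X$ contains a non-normal ruled surface of degree $n$. With that exception, this proves the Castelnuovo bound conjecture for Gopakumar–Vafa invariants.

## INTRODUCTION.

Let $X$ be a smooth complex projective threefold of Picard number one, $H$ its ample generator, and $n=H^3$. This paper studies two related questions. *How large can the genus of a curve of degree $d$ on $X$ be? If $X$ is Calabi–Yau, beyond which genus do its Gopakumar–Vafa invariants of degree $d$ vanish?*

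The expected answer to the first question is
$$2g-2\le K_X\cdot C+\frac{d^2}{n}+d,\tag{$*$}$$
with equality for the complete intersection of a member of $|H|$ and a member of $|tH|$. The expected answer to the second is the *Castelnuovo bound conjecture* ([H-K-Q]; [Li], Conjecture 1.1):
$$\mathrm{GV}_{g,d}=0\quad\text{for}\quad g>\frac{d^2}{2n}+\frac d2+1.$$
The conjecture follows if $(*)$ holds for the arithmetic genus of all one-dimensional subschemes of $X$.

The papers [L-R] and [A-F-K-P-S] deduce these statements from the conjectural inequality of [B-M-T]. In this way the conjecture is known for the quintic and for the $(2,4)$ complete intersection. Without that inequality, [Li] obtains the correct quadratic term for $d\gg0$, and [D-R-S1] improves the linear term. The paper [D-R-S2] proves the conjecture for complete intersections in projective space when $d\gg n$. It also proves it up to an additive error $11n/24+3$ when $H$ is very ample and $d\gg n$. The best result for all Calabi–Yau $X$ and all $d$ is that of [L-L-P-Z], with error $660\,m^{8/3}n$, where $mH$ is very ample.

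Here $(*)$ is proved in every degree and with no error term:

- for the geometric genus, on every $X$;
- for the arithmetic genus of integral curves, on every Calabi–Yau $X$;
- for all one-dimensional subschemes, on every Calabi–Yau $X$ containing no *exceptional* surface.

An exceptional surface is a particular kind of non-normal, birationally ruled surface of class $H$ (Definition 1.3). The conjecture follows, for example, for the smooth weighted complete intersections, for complete intersections in Grassmannians, and for the Pfaffian threefold of degree 14. We cannot exclude exceptional surfaces on an arbitrary Calabi–Yau threefold, so the conjecture is not proved in full generality. If one exists, the error we obtain is at most $(n+7)/8$.

The analysis of a hyperplane section follows Harris [Ha]. Its fixed components are controlled by uniform position and by the Picard group of the threefold, as in [dC], (1.6) and (2.6), for the quadric. Pulling back by Frobenius to suppress lower order terms goes back to Gieseker [Gi]. Limiting the resulting instability by differentiation is the method of [SB] and [L-L-P-Z]. For an ideal sheaf we measure this instability by the singularities of surfaces (Lemma 1.8), and this is what removes the error term. No stability conditions are used.

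The results are stated in §1, which also contains three lemmas. In §2 the bound is reduced to numerical conditions on the surfaces through the curve. These conditions are checked in §3. Two remaining questions are listed in §4.

## 1. PRELIMINARIES.

The ground field is $\mathbb C$ unless another is specified. A surface $S\subset X$ has *type* $s$ if it is numerically equivalent to $sH$. Surfaces of type 1 are integral. *Calabi–Yau* means $K_X\simeq\mathcal O_X$. A *curve* is a closed subscheme of dimension one, and $p_a(C)=1-\chi(\mathcal O_C)$. Removing embedded and isolated points can only increase $p_a$, so we assume there are none.

**(1.1)** *Throughout, $X$ is a smooth projective threefold whose Néron–Severi group modulo torsion is generated by the ample divisor $H$, and $n=H^3$. The curve $C\subset X$ has reduced components $C_i$ of degrees $d_i=H\cdot C_i$, and has length $\lambda_i$ along $C_i$. We put*
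$$d=\sum\lambda_id_i,\qquad \nu(C)=2p_a(C)-2-K_X\cdot C .$$

**(1.2) Definition.** Let $R$ be a two-dimensional regular local ring, essentially of finite type over an algebraically closed field. Let $f\in R$ have no multiple factors, and let $m(f)$ be its multiplicity. Let $j(f)$ be the Samuel multiplicity in $R/(f)$ of the Jacobian ideal, which is generated by the $\partial f$ for all derivations $\partial$ of $R$ over the ground field.

Thus $j(f)\le\operatorname{length}R/(f,\partial f)$, with equality for general $\partial$. We have $j(f)=0$ if $m(f)\le1$, and
$$j(f_1f_2)=j(f_1)+j(f_2)+2\operatorname{length}R/(f_1,f_2).\tag{1.2.1}$$

For a reduced surface $S\subset X$ and an integral curve $\Gamma$, taking $R=\mathcal O_{X,\Gamma}$ defines $m_\Gamma(S)$ and $j_\Gamma(S)$. Let $\delta_\Gamma(S)$ be the colength of $\mathcal O_{S,\Gamma}$ in its normalization. For $\Gamma=C_i$ we write $m_i,j_i,\delta_i$. Set
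$$J(S)=\sum_\Gamma j_\Gamma(S)\,H\cdot\Gamma,\qquad \Delta(S)=\sum_\Gamma\delta_\Gamma(S)\,H\cdot\Gamma .$$

A plane curve singularity with Milnor number $\mu\le2\delta$ meets its general polar with multiplicity $\mu+m-1$ [Te]. Applied to a general transversal section of $S$, this gives, for $m\ge2$,
$$m(m-1)\le2\delta,\qquad j\le2\delta+m-1\le3\delta.\tag{1.2.2}$$

**(1.3) Definition.** A surface $S$ on a Calabi–Yau threefold $X$ is *exceptional* if it has type 1 and $J(S)>2n$.

**(1.4) Theorem.** *Notation as in (1.1).*

*(a) If $C$ is integral of geometric genus $g$, then $2g-2\le K_X\cdot C+d^2/n+d$.*

*(b) Let $X$ be Calabi–Yau. Assume that $C$ is integral, or that no $C_i$ lies in the singular locus of an exceptional surface. Then*
$$p_a(C)\le\frac{d^2}{2n}+\frac d2+1 .$$

*(c) If $X$ is Calabi–Yau, then every curve satisfies*
$$p_a(C)\le\frac{d^2}{2n}+\frac d2+1+\frac{(n+1)(n+3)}{8n}.$$

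**(1.5) Corollary.** *The Castelnuovo bound conjecture holds for a Calabi–Yau $X$ if, on some deformation of $X$, every surface of type 1 is normal or is not birationally ruled. It also holds for the Calabi–Yau threefolds in the families of (3.7) and (3.8).*

**(1.6) Lemma.** *Let $X$ be Calabi–Yau and $S$ integral of type $s$. Then*
$$2\Delta(S)\le(s^2+s)n+2.$$
*If $2\Delta(S)>s^2n$, then $S$ is birationally ruled. In particular, exceptional surfaces are non-normal and birationally ruled.*

*Proof.* Let $\widetilde S$ be a resolution. Since $S$ is Gorenstein, the conductor has degree $2\Delta(S)$ on the normalization. Hence $K_{\widetilde S}\cdot H=s^2n-2\Delta(S)$. If this is negative, then $\widetilde S$ is ruled and $\chi(\mathcal O_{\widetilde S})\le1$. Kawamata–Viehweg vanishing then gives
$$0\le\chi(K_{\widetilde S}+H)\le1+\tfrac12(K_{\widetilde S}\cdot H+sn).$$
Finally, an exceptional surface has $\Delta(S)>2n/3$ by (1.2.2). Q.E.D.

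The next lemma replaces the lemma of Gieseker used in [Ha].

**(1.7) Lemma.** *Let $D$ be a smooth, geometrically connected projective curve over any field, and $L$ a very ample line bundle of degree $e$. There is a constant $q_0$, depending only on $e$ and the genus, with the following property. If $B$ is a line bundle and $W\subset H^0(B)$ is base point free of codimension $c$, then for all $q\ge0$ the codimension $c_q$ of $W\cdot H^0(L^q)$ in $H^0(B\otimes L^q)$ satisfies*
$$c_q\le\max(0,\ c-eq+q_0).$$

*Proof.* We may assume the field algebraically closed. Multiplication by one section gives $c_q\le c+eq$. Choose $q_1$ with $eq_1>2g(D)-2$ and $q_1\ge0$, and let $E=\ker(W\otimes\mathcal O_D\to B)$. For $q\ge q_1$,
$$c_q=h^1(E\otimes L^q)=h^0(E^\vee\otimes\omega_D\otimes L^{-q}).$$
If this is nonzero, Hopf's lemma on bilinear maps without zero divisors gives $c_{q_1}\ge c_q+h^0(L^{q-q_1})-1$. So $q_0=2eq_1+g(D)$ works. Q.E.D.

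**(1.8) Lemma.** *Let $R$ be as in (1.2), of characteristic $p$. Let $I$ be an ideal of colength $\lambda$, and let $\mathfrak a=I^{[p]}$ be generated by the $p$-th powers of its elements. For $G\ne0$ put $r(G)=\operatorname{length}R/(\mathfrak a:G)$.*

*(a) $r(1)=\lambda p^2$, and $r(G)\ge\lambda p^2-\lambda p\operatorname{mult}(G)$.*

*(b) Let $f=\prod f_l$ be a product of distinct primes, and $G=\prod f_l^{a_l}$ with $0<a_l<p$. Then*
$$0\le r(G/f)-2r(G)+r(Gf)\le j(f).$$

*Proof.* (a) Frobenius is flat, so $R/\mathfrak a$ has a filtration with $\lambda$ factors $R/\mathfrak m^{[p]}$. For a general parameter $y$ it follows that
$$r(1)-r(G)=\operatorname{length}R/(\mathfrak a,G)\le\lambda\operatorname{length}R/(y^p,G)=\lambda p\operatorname{mult}(G).$$

(b) Let $B'\subset B$ be the images of $(\mathfrak a:G/f)$ and $(\mathfrak a:G)$ in $O=R/(f)$. The kernel and cokernel of $f$ on $R/(\mathfrak a:G)$ have the same length, so $r(G)-r(Gf)=\operatorname{length}O/B$. The second difference is therefore the length of $B/B'$.

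Every derivation $\partial$ preserves $\mathfrak a$. Put $\theta=f\,\partial G/G\in R$. If $xG\in\mathfrak a$, then
$$(G/f)(f\,\partial x+x\theta)=\partial(xG)\in\mathfrak a .$$
Hence $\theta B\subset B'$. Modulo $f_l$ we have $\theta=a_l\,\partial f$, and $a_l$ is a unit. For general $\partial$, then, $\theta$ is a nonzerodivisor of $O$ and $O/\theta O$ has length $j(f)$. Since $B$ has finite colength, $B/\theta B$ has the same length. Q.E.D.

## 2. THE ANALYSIS OF THE THICKENED CURVE.

Call $\varphi:[0,1]\to\mathbb R$ *admissible for* $(\lambda,m,j)$ if
$$\varphi(0)=\lambda,\qquad \varphi(c)\ge\max\big(0,\lambda(1-mc)\big),\qquad \varphi(c)-jc^2/2\ \text{ is concave}.$$

For a real number $k_0\ge1$, consider the following conditions, in which $s$ denotes the type of $S$.

**(A)** Every integral surface $S$ satisfies $\sum\lambda_id_im_i(S)\le s\max(n,d)$.

**(B1)** For every integral surface $S$, and all $\varphi_i$ admissible for $(\lambda_i,m_i(S),j_i(S))$,
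$$\sum d_i\varphi_i(c)\ge(1-sc)(d-k_0nsc)\qquad(0\le c\le1/s).$$

**(B2)** Every reduced reducible surface $S$ satisfies $\sum d_ij_i(S)\le2k_0ns^2$.

This section proves the following.

**(2.1) Proposition.** *If (A) holds, or if both (B1) and (B2) hold, then*
$$\nu(C)\le\frac{d^2}{n}+d+\frac{nk_0(k_0-1)}3 .$$

It is enough to prove the inequality with $k_0$ replaced by an arbitrary $k>k_0$, which we now fix.

**(2.2)** Choose $b_0$ such that $b_0H$ is very ample with section ring generated in degree one. Choose $a\ge b_0$ such that $T_X(aH)$ is globally generated, and an integer $N\ge\max(1,a/(k-1))$. A multiple $b$ of $b_0$ will be fixed in (2.4).

Spread out the data over a finitely generated subring $A\subset\mathbb C$. We shall invert finitely many elements of $A$. For the rest of this section, $X$ and $C$ denote the fibres over the algebraic closure $\mathbb F$ of a residue field of characteristic $p$, and $X_{\mathbb C}$ is the original threefold. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $p\to\infty$.

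Let $V=H^0(X,bH)$, and let $\mathcal Y\subset X\times|bH|$ be the universal divisor. Let $Y$ be its generic fibre, a smooth surface over the function field $\mathbb K$ of $|bH|$. On $Y$ we have $H^2=bn$, and $K_Y$ is numerically a fixed multiple of $H$.

Since $\mathcal Y\to X$ is a projective bundle:

- $\operatorname{Pic}X\to\operatorname{Pic}Y$ is surjective;
- $C_i\cap Y$ is a single closed point $P_i$, separable of degree $bd_i$;
- $C\cap Y$ has length $\lambda_i$ at $P_i$.

For a reduced curve $S\subset Y$, define $m_i(S)$ and $j_i(S)$ by (1.2), using $R=\mathcal O_{Y,P_i}$ and *all* its derivations over $\mathbb F$. Its type is the rational number $s=H\cdot S/(bn)$.

**(2.3) Lemma.** *Every reduced curve $S\subset Y$ satisfies $\sum d_ij_i(S)\le n(s^2+as)$.*

*Proof.* Let $\mathcal M=\ker(V\otimes\mathcal O_X\to\mathcal O_X(bH))$. It is a quotient of a sum of copies of $\Omega_{\mathbb P}(1)|_X$, where $X\subset\mathbb P$ is embedded by $b_0H$. So $\mathcal M(b_0H)$ is globally generated.

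The bundle $\mathcal T=T_{\mathcal Y}|_Y$ is an extension of $T_X|_Y$ by a quotient of $\mathcal M|_Y$. Hence, on the normalization of a component $S'$ of $S$, every invertible quotient of $\mathcal T$ has degree at least $-aH\cdot S'$.

The differential of the equation of $S$ is a map $\mathcal T|_S\to\mathcal O_S(S)$. It is generically nonzero on each component, because $\mathbb F$ is perfect. On the normalization of $S$, its cokernel has degree at least $\sum bd_ij_i(S)$. Therefore
$$\sum bd_ij_i(S)\le S^2+aH\cdot S,$$
and $S^2\le s^2bn$ by the Hodge index theorem. Q.E.D.

The constant $a$, and hence $N$, does not depend on $b$.

**(2.4) Lemma.** *One can choose $b$ and shrink $\operatorname{Spec}A$ so that the following holds for large $p$. For every reduced curve $S\subset Y$ of type $s\le N$, there is a reduced surface $S^0\subset X_{\mathbb C}$ of type $s$, reducible if $S$ is, with*
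$$m_i(S)=m_i(S^0),\qquad j_i(S)\le j_i(S^0).$$
*In particular $s$ is an integer.*

*Proof. Step 1: the choice of $b$.* Let $T=\{f=0\}$ be a reduced surface. Call $P\in C_i$ *ordinary* for $T$ if:

- $P$ is a smooth point of $C_{\rm red}$, and $\operatorname{mult}_PT=m_i(T)$;
- for some vector field $v$ near $P$, the scheme $f=vf=0$ is locally supported in $C_i$ and has length $j_i(T)$ along $C_i$.

All but finitely many points of $C_i$ are ordinary.

Surfaces of type at most $N$ form a bounded family. By noetherian induction, one integer $M$ bounds both the number of non-ordinary points and $h^0(\mathcal O_X(T))$. Choose a multiple $b>b_0M$ of $b_0$ such that $H^1(L-bH)=0$ for every $L\equiv sH$ with $1\le s\le N$.

These are constructible conditions on schemes of finite type over $A$, and so are reducibility and the values of $m_i,j_i$. After shrinking $\operatorname{Spec}A$, they hold on every geometric fibre. Moreover, every reduced surface of type at most $N$ on such a fibre shares its type, its reducibility and its numbers $m_i,j_i$ with a complex surface.

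*Step 2: lifting $S$.* Write $\mathcal O_Y(S)=L|_Y$. Then $0<H^2\cdot L\le Nn$. The number $H\cdot L^2=S^2/b$ is bounded above by the Hodge index theorem. It is bounded below by adjunction on the geometric components of $S$.

Line bundles with these two numbers bounded form a bounded family over $A$ ([Kl], 3.13). After shrinking again, the two numbers are those of a line bundle on $X_{\mathbb C}$, namely $sn$ and $s^2n$ with $s$ an integer. The Hodge index theorem gives $L\equiv sH$.

By the choice of $b$, we have $S=T\cap Y$ for a surface $T\subset X_{\mathbb K}$. Lifting each component separately, we may take $T$ reducible if $S$ is. The surface $T$ is reduced, and it is geometrically reduced when $p>Nn$. Let $S^0$ be a complex surface with the invariants of $T_{\overline{\mathbb K}}$.

*Step 3: uniform position.* The $bd_i$ geometric points of $P_i$ are conjugate over $\mathbb K$, and $T$ is defined over $\mathbb K$. So either all of them are ordinary or none is. Since $bd_i>M$, all are. As $Y$ is transversal to $C_i$, this gives $m_i(S)=m_i(T)$. It also gives $\operatorname{length}\mathcal O_Y/(f,vf)=j_i(T)$ at each of these points, with $v$ as in Step 1.

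It remains to see that the Jacobian ideal of $S$ at $P_i$ contains the restriction of that of $T$. Write $f=\sum y_lf_l$, with at most $M$ terms, where $y_l\in\mathbb K$ and $f_l\in H^0(X,L)$. Let $\xi=\xi_0+\sum t_\alpha\xi_\alpha$ be the equation of $Y$, where the $\xi$'s form a basis of $V$ and $\mathbb K=\mathbb F(t_\alpha)$.

Let $\partial$ range over the derivations of $\mathbb K/\mathbb F$ that kill all the $y_l$. The sections $\partial\xi$, together with $\xi$, span a subspace of codimension at most $M$ in $V\otimes\mathbb K$. Since $bH$ separates any $M+1$ points, some $\partial\xi$ does not vanish at $P_i$.

Use local trivializations defined over $\mathbb F$. For any local vector field $v$ on $X$, the derivation $v-(v\xi/\partial\xi)\,\partial$ kills $\xi$. It therefore acts on $\mathcal O_{Y,P_i}$, and it sends $f$ to $vf$. Q.E.D.

Let $C'\subset X$ be defined by $\mathcal I_C^{[p]}$. Put $Z=C'\cap Y$, with ideal $\mathfrak a$. For an effective divisor $F$ on $Y$, set
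$$u(F)=\frac{H\cdot F}{bnp},\qquad \rho(F)=\frac{\dim_{\mathbb K}\mathcal O_Y/(\mathfrak a:\mathcal I_F)}{bnp^2}.$$
Put $\eta=d/n=\rho(0)$ and $U=\min(1,\eta/k)$. Define
$$\Phi(u)=(1-u)(\eta-ku)\quad(0\le u\le U),\qquad \Phi(u)=0\quad(u\ge U).$$
The function $\Phi$ is convex, and $\Phi''=2k$ on $(0,U)$.

**(2.5) Claim.** *Uniformly in $F$, one has $\rho(F)\ge\Phi(u(F))-o(1)$.*

*Proof.* Suppose that, along a sequence $p\to\infty$, the maximum of $\Phi(u(F))-\rho(F)$ is at least $\varepsilon>0$. The maximum is attained, since only finitely many positive values occur. Let $F$ attain it. Then $F\ne0$, and $u=u(F)$ stays below $U$ by a fixed amount.

By (2.4), every component of $F$ has type at least 1. So its multiplicity is at most $up<p$. Let $S=F_{\rm red}$ have type $s$, and put $\sigma=s/p$. Comparing $F$ with $F\pm S$ and applying (1.8b) gives
$$\Phi(u+\sigma)-2\Phi(u)+\Phi(u-\sigma)\le\rho(F+S)-2\rho(F)+\rho(F-S)\le\frac{\sum d_ij_i(S)}{np^2}.\tag{2.5.1}$$
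Since $[u-\sigma,u]\subset[0,U]$, the left side is at least $k\sigma^2$. Lemma 2.3 gives $ks^2\le s^2+as$, so $s\le N$. Thus (2.4) applies to $S$ and to its components.

Assume (A). By (1.8a),
$$\rho(F)\ge\eta-u\max(1,\eta)\ge(1-u)(\eta-u)\ge\Phi(u),$$
because $u\le\min(1,\eta)$. This is a contradiction.

Assume (B1) and (B2). For large $p$ we have $u+\sigma\le U$, so the left side of (2.5.1) equals $2k\sigma^2$. Hence $\sum d_ij_i(S^0)\ge2kns^2$. By (B2), $S^0$ is integral. So $S$ is irreducible and $F$ is a multiple of $S$.

Let $f$ be an equation of $S$ at $P_i$. For $c\in[0,1]\cap\frac1p\mathbb Z$, put $\varphi_i(c)=r(f^{cp})/p^2$, and interpolate linearly. Pass to a subsequence on which $s$ and the numbers $m_i(S^0),j_i(S^0)$ are constant.

By (1.8), the $\varphi_i$ are convex, nonincreasing and uniformly Lipschitz. Along a further subsequence they converge uniformly. By (1.8) again, the limits are admissible for $(\lambda_i,m_i(S^0),j_i(S^0))$. Now (B1) gives
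$$n\rho(F)=\sum d_i\varphi_i(u/s)\ge n\Phi(u)-o(1),$$
again a contradiction. Q.E.D.

The extremal numerical function is the trapezoid
$$\gamma(\tau)=\max\Big(0,\ \min\Big(\tau,\ U,\ \frac{\eta+k-\tau}{2k-1}\Big)\Big),\qquad h^*(\tau)=\int_\tau^\infty\gamma .$$
For $0\le u\le U$ put
$$Q_\tau(u)=\eta-\Phi(u)-\tau u+\frac{u^2}2=(\eta+k-\tau)u-\frac{2k-1}2u^2 .$$
For $\tau\ge U$, the maximum of $Q_\tau$ on $[0,U]$ is attained at $\gamma(\tau)$ and equals $h^*(\tau)$. For $\tau\le U$ we have $h^*(\tau)=\eta-\tau^2/2$. It follows that, for all $\tau\ge0$ and $0\le u\le\gamma(\tau)$,
$$\eta-\frac{\tau^2}2\le h^*(\tau),\qquad Q_\tau(u)+\frac{(\gamma(\tau)-u)^2}2\le h^*(\tau).\tag{2.6}$$
The first inequality holds because $\gamma(\tau)\le\tau$. The second follows from $Q_\tau''\le-1$ when $\tau\ge U$, and from $\Phi(u)\ge(U-u)^2$ when $\tau\le U$.

For $t\ge0$ a multiple of $b_0$, and $\tau=t/p$, define
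$$h(\tau)=\frac{h^1(Y,\mathfrak a(tH))}{bnp^2}.$$

**(2.7) Claim.** *Uniformly in $\tau$, one has $h(\tau)\le h^*(\tau)+o(1)$. Moreover $h(\tau)=0$ beyond a bound independent of $p$.*

*Proof.* The scheme $C\cap Y$ lies in a complete intersection of two curves of a fixed type $t_0$. The $p$-th powers of their equations vanish on $Z$. The Koszul complex then gives $H^1(\mathfrak a(tH))=0$ for $t\ge2pt_0+O(1)$, which is the second assertion.

Choose $\tau$ maximizing $h-h^*$. If $H^0(\mathfrak a(tH))=0$, Riemann–Roch gives $h(\tau)=\eta-\tau^2/2+o(1)$, and (2.6) applies.

Otherwise $t>0$. Let $F$ be the fixed part of this linear system, and put
$$u=u(F),\qquad B=tH-F,\qquad \mathfrak b=(\mathfrak a:\mathcal I_F).$$
Then $H^0(\mathfrak b(B))=H^0(\mathfrak a(tH))$, and the former system has finite base locus. Take a general $D\in|b_0H|$ on $Y$, missing $Z$ and this base locus. Put $e=D^2=b_0^2bn$.

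Let $c_q$ be the codimension of the image of $H^0(\mathfrak b(B+qD))$ in $H^0(\mathcal O_D(B+qD))$. The restriction sequence for $\mathfrak a(tH)$, together with Riemann–Roch on $D$, gives
$$c_0+F\cdot D\le h^1(\mathfrak a((t-b_0)H))-h^1(\mathfrak a(tH))+O(1).$$
By the choice of $\tau$, the difference of $h$ between $\tau-b_0/p$ and $\tau$ is at most that of $h^*$. Hence
$$0\le c_0\le b_0bnp\,(\gamma(\tau)-u)+O(1).$$
In particular $u\le\gamma(\tau)+o(1)$.

The map $H^0(\mathcal O_Y(qD))\to H^0(\mathcal O_D(qD))$ is onto for all $q$ beyond a fixed bound. For those $q$, Lemma 1.7 gives $c_q\le\max(0,c_0-eq+O(1))$. For the others, $c_q\le c_0+eq$. Therefore
$$h^1(\mathfrak b(B))\le\sum_{q\ge1}c_q\le bnp^2\,\frac{(\gamma(\tau)-u)^2}2+O(p).$$

Now compare Riemann–Roch for $\mathfrak a(tH)$ and $\mathfrak b(B)$, which have the same $h^0$. We have $F^2\le bnp^2u^2$ by the Hodge index theorem, $K_Y\cdot F=O(p)$, and $h^2(\mathfrak a(tH))=O(1)$. This yields
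$$h(\tau)\le\eta-\rho(F)-\tau u+\frac{u^2}2+\frac{(\gamma(\tau)-u)^2}2+o(1).$$
By (2.5) and (2.6), the right side is at most $h^*(\tau)+o(1)$. Q.E.D.

*Proof of (2.1).* The sequence $0\to\mathcal O_{C'}((t-b)H)\to\mathcal O_{C'}(tH)\to\mathcal O_Z\to0$ over $\mathbb K$ gives
$$h^1(\mathcal O_{C'}((t-b)H))-h^1(\mathcal O_{C'}(tH))\le h^1(\mathfrak a(tH))+h^1(\mathcal O_X((t-b)H)).$$
Adding over $t=b,2b,\dots$ and using (2.7), we obtain
$$-\chi(\mathcal O_{C'})\le np^3\int_0^\infty h^*+o(p^3).$$

On the other hand, $\mathcal O_{C'}$ is the Frobenius pullback of $\mathcal O_C$. Frobenius multiplies $\mathrm{ch}_i$ by $p^i$, and $\mathrm{ch}_3(\mathcal O_C)=-\nu(C)/2$. Thus $-\chi(\mathcal O_{C'})=p^3\nu(C)/2+O(p^2)$.

Let $p\to\infty$ and slice the trapezoid horizontally:
$$\frac{\nu(C)}n\le2\int_0^\infty\tau\gamma(\tau)\,d\tau=\int_0^U\Big[\big(\eta+k-(2k-1)u\big)^2-u^2\Big]du .$$
For both $U=1$ and $U=\eta/k$, the last integral equals
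$$\eta^2+\eta+\frac{k(k-1)}3\big(1-(1-U)^3\big).$$
Q.E.D.

## 3. DISCUSSION: When do the conditions hold?

We return to characteristic zero.

**(3.1)** *Proof of (1.4a).* If (A) holds, apply (2.1) with $k_0=1$ and use $g\le p_a(C)$.

Otherwise some integral surface $S$ of type $s$ has multiplicity $m$ along $C$ with $md>s\max(n,d)$. In particular $m\ge2$. Let $c\le2/m$ be the log canonical threshold of $S$ at the generic point of $C$. Then $C$ is a log canonical centre of $(X,cS)$. (If $c=1$, then $m=2$ and the blow-up of $C$ shows this.)

By adjunction ([F-H], Theorem 1.1), the pullback of $K_X+cS$ to the normalization of $C$ is the sum of the canonical divisor, an effective divisor and a nef divisor. That theorem requires log canonicity only at the generic point of the centre. Hence
$$2g-2-K_X\cdot C\le\frac{2sd}m<2\min\Big(d,\frac{d^2}n\Big)\le d+\frac{d^2}n .$$
Q.E.D.

To check (B1), fix an integral surface of type $s$ and a component $C_i$, and omit the index $i$. Call $w$ a *weight* if every admissible $\varphi$ satisfies
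$$\varphi(c)\ge(1-sc)(\lambda-wc/s)\qquad(0\le c\le1/s).$$
Then (B1) holds for this surface as soon as there are weights with $\sum d_iw_i\le k_0ns^2$.

**(3.2) Lemma.** *The following numbers are weights:*

1. *$j/2$, always;*
2. *$0$, if $m\le s$;*
3. *$5\delta/4$, if $s\ge2$;*
4. *$m$, if $s=\lambda=1$;*
5. *$4\delta/(2\delta+1)$, if $s=\lambda=1$ and $m=2$;*
6. *$5/2$, if $s=\lambda=1$ and $m=\delta=3$.*

*Proof.* Items 2 and 4 follow from $\varphi\ge\max(0,\lambda(1-mc))$. For $0\le\alpha<\beta\le1$ and $c\in[\alpha,\beta]$, concavity gives
$$\varphi(c)\ge(\beta-c)\Big[\frac{\lambda(1-m\alpha)}{\beta-\alpha}-\frac j2(c-\alpha)\Big].\tag{3.2.1}$$
Here $j$ may be replaced by any larger number. Taking $\alpha=0$ and $\beta=1/s$ proves item 1.

If $m=\delta=3$, then $j\le8$. When also $\lambda=1$, we get
$$\varphi\ge1-3c\ \text{ on }[0,\tfrac16],\qquad \varphi\ge(\tfrac12-c)(\tfrac{13}6-4c)\ \text{ on }[\tfrac16,\tfrac12].\tag{3.2.2}$$
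Both bounds are at least $(1-c)(1-5c/2)$ on their intervals. For the second, the difference is $\frac1{12}-\frac23c+\frac32c^2>0$. For $c\ge1/2$ the product $(1-c)(1-5c/2)$ is nonpositive. This proves item 6.

For item 3 we may assume $m>s$. If $\delta\ge2(m-1)$, then $j/2\le5\delta/4$ by (1.2.2). The only other case is $m=\delta=3$ and $s=2$, where we need $\varphi\ge(1-2c)(\lambda-15c/8)$. For $\lambda=1$ this follows from (3.2.2). For $\lambda\ge2$, take $\alpha=0$, $\beta=2/3$ and $j=8$ in (3.2.1). The result exceeds the required bound by $(\lambda/2-19/24)c+c^2/4\ge0$.

For item 5, take $j=2\delta+1$, $w=2-2/j$ and $z=c-\frac12$. We need $1-c-\varphi\le w(\frac14-z^2)$. If $|z|\ge1/j$, the left side is at most $\frac12-|z|$, and $w(\frac12+|z|)\ge1$. If $|z|\le1/j$, then (3.2.1) with $\alpha=\frac12-\frac1j$ and $\beta=\frac12+\frac1j$ bounds the left side by $w/4-jz^2/2$. This suffices because $j/2\ge w$. Q.E.D.

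In (3.3)–(3.6), $X$ is Calabi–Yau.

**(3.3)** Put $n_1=n+2/(n+1)$. Then
$$\frac{5(3n+1)}{16}\le n_1,\qquad \frac{5(n+1)}6\le n_1.$$
For $k_0=n_1/n$, the error term in (2.1) is at most $2/(3n)$. Since $\nu(C)-d^2/n-d$ lies in $\frac1n\mathbb Z$, *conditions (B1) and (B2) with $k_0n=n_1$ imply the exact bound.*

Assume from now on that $k_0n\ge n_1$. For an integral surface of type $s\ge2$, item 3 of (3.2) and Lemma 1.6 give weights with
$$\sum d_iw_i\le\frac58\big((s^2+s)n+2\big)\le\frac{5(3n+1)}{16}\,s^2\le k_0ns^2 .$$
So (B1) needs to be checked only for surfaces of type 1.

Next let $S=\sum S_l$ be reduced and reducible, with components of types $s_l$. By (1.2.1),
$$\sum_id_ij_i(S)\le\sum_l\sum_id_ij_i(S_l)+2n\sum_{l<l'}s_ls_{l'} .$$
Hence (B2) holds for $S$ if every component satisfies
$$\sum_id_ij_i(S_l)\le2k_0ns_l^2+ns_l(s-s_l).\tag{3.3.1}$$
For $s_l\ge2$ this is automatic, since (1.2.2) and (1.6) give
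$$J(S_l)\le\tfrac32(s_l^2+s_l)n+3\le2n_1s_l^2+ns_l .$$

**(3.4)** *Proof of (1.4c), and of (1.4b) under its second hypothesis.* Suppose that every surface of type 1 satisfies $\sum d_ij_i\le2k_0n$. Then (B1) holds by item 1 of (3.2), and (3.3.1) holds as well.

If no $C_i$ lies in the singular locus of an exceptional surface, then $\sum d_ij_i\le2n$ for every surface of type 1. We may take $k_0n=n_1$.

In general, $J(S)\le3\Delta(S)\le3(n+1)$ for $S$ of type 1. Taking $k_0=3(n+1)/(2n)$ in (2.1) gives
$$\nu(C)\le\frac{d^2}n+d+\frac{(n+1)(n+3)}{4n}.$$
Q.E.D.

**(3.5)** *Proof of (1.4b) for integral $C$.* Take $k_0n=n_1$. If a surface of type 1 is singular along $C$, then (1.2.2) and (1.6) give
$$m(m-1)d\le2\delta d\le2n+2,\qquad dj\le2n+2+(m-1)d.\tag{3.5.1}$$

*Condition (B2).* Let $S_l$ be a component of type 1 of a reducible $S$, and assume it is singular along $C$. If no other component contains $C$, then $d\,j(S)\le3n+3\le2ns^2$, and (B2) holds for $S$.

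Otherwise, intersecting $S_l$ with another component through $C$ gives $md\le n(s-1)$. Then (3.3.1) follows from (3.5.1) if $d\ge2$, and also if $d=1$ and $n\le3$. If $d=1$ and $n\ge4$, then (3.5.1) forces $m\le n-1$, and (3.3.1) follows again.

*Condition (B1).* Let $S$ have type 1. If $m\le1$ or $md\le n$, use item 2 or item 4 of (3.2). Otherwise (3.5.1) leaves only $m=\delta=3$ and $m=2$.

If $m=\delta=3$, or if $m=2$ and $\delta\ge2$, items 6 and 5 give $wd\le5(n+1)/6\le n_1$. If $m=2$ and $\delta=1$, item 5 gives $wd=4d/3$.

The theorem therefore follows unless some surface $S$ of type 1 is singular along $C$ and $d>3n_1/4$. We treat this case directly.

By (1.6), $S$ is ruled, so $X$ contains rational curves. Since $X$ has Picard number one, its Albanese map is then constant, so $H^1(\mathcal O_X)=0$. By Yau's theorem, $c_2(X)\cdot H>0$ unless $X$ is an étale quotient of an abelian threefold, which the rational curves exclude. Thus
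$$\chi(\mathcal O_X(S))=\frac n6+\frac{c_2(X)\cdot H}{12}\ge\Big\lfloor\frac n6\Big\rfloor+1 .$$

Let $\pi:\widetilde S\to S$ be a resolution. The adjoint ideal $\mathcal J\subset\mathcal I_C$ of $S$ fits in an exact sequence ([La], 9.3.48)
$$0\to\omega_X\to\omega_X(S)\otimes\mathcal J\to\pi_*\omega_{\widetilde S}\to0 .$$
The map $H^2(\pi_*\omega_{\widetilde S})\to H^3(\omega_X)$ is a surjection of one-dimensional spaces, and $H^2(\omega_X)=0$. Hence $H^2(\mathcal J(S))=0$. Since $\mathcal I_C/\mathcal J$ is supported in dimension at most one, also $H^2(\mathcal I_C(S))=0$.

A second member of $|S|$ through $C$ would meet $S$ in a cycle of degree $n$ containing $2C$. This is impossible, so $h^0(\mathcal I_C(S))=1$. Therefore $\chi(\mathcal I_C(S))\le1$, which gives
$$\nu(C)\le2d-2\lfloor n/6\rfloor .$$

It remains to check that $d(n-d)\le2n\lfloor n/6\rfloor$.

- For $n\le5$, the inequality $d>3n_1/4$ forces $d\ge n$.
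- For $n\ge6$ and $n\ne11$, we have $d(n-d)<3n^2/16\le2n\lfloor n/6\rfloor$.
- For $n=11$, we have $d\ge9$ and $d(n-d)\le18$.

This completes the proof of Theorem 1.4. Q.E.D.

**(3.6)** *Proof of (1.5).* Suppose $X$ has no exceptional surface. By (1.4b), the spaces of stable pairs of degree $d$ and Euler characteristic less than $-(d^2/n+d)/2$ are empty. The function $d^2/n+d$ is superadditive, so the logarithm of the stable pair series has the same vanishing. The Gopakumar–Vafa expansion then gives the conjecture by induction on $d$. This is the reduction used in [L-R] and [Li], §6.

The invariants are unchanged under deformation. It remains to apply Lemma 1.6 and the two examples below. Q.E.D.

**(3.7) Example.** Let $X$ be a quasi-smooth weighted complete intersection with equations $f_l$ of degrees $e_l\ge2$. Assume that $\mathbb G_m$ acts freely on its punctured cone and that $\operatorname{Pic}X$ is generated by $\mathcal O(1)$. This includes the thirteen families of [H-K-Q].

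A surface of type 1 is cut out by a form $x$ of weight one. Suppose it is singular along a curve $\Gamma$. On the punctured cone over $\Gamma$ we can write $dx=\sum\mu_l\,df_l$, where $\mu_l$ is regular and homogeneous of degree $1-e_l<0$. Then all the $\mu_l$ vanish, which is absurd. So every surface of type 1 is normal.

**(3.8) Example.** Let a connected group act linearly on a projective space, with an orbit of dimension $r+3$ whose boundary has codimension at least 4. Let $X$ be the intersection of the orbit with $r$ very general hypersurfaces. Assume that $X$ is as in (1.1), with $H$ the hyperplane class. This includes the Calabi–Yau complete intersections in Grassmannians and the Pfaffian threefold of degree 14.

We use the argument of Clemens and Ein ([Cl], [Ei]). Let $\mathcal X$ be the universal family. Its tangent bundle along $X$ is generated by the vector fields of the group and by the kernels of the evaluation maps $H^0(\mathcal O_{\mathbb P}(e_l))\otimes\mathcal O_X\to\mathcal O_X(e_l)$, where the $e_l$ are the degrees of the hypersurfaces. Hence $T_{\mathcal X}|_X(H)$ is globally generated.

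Let $S\subset X$ be integral of type $s$. Since $X$ is very general, $S$ deforms over an étale neighbourhood in the parameter space, together with a resolution $\widetilde S$ on which its Jacobian ideal is invertible. The normal sheaf of $\widetilde S\to X$ modulo torsion is then a line bundle quotient of $T_{\mathcal X}|_{\widetilde S}$. Its degree is $s^2n-J(S)$, so
$$J(S)\le(s^2+s)n\le2s^2n .$$

By item 1 of (3.2) and by (1.2.1), conditions (B1) and (B2) hold with $k_0=1$. Thus $(*)$ holds for the arithmetic genus of every curve on $X$, whether or not $X$ is Calabi–Yau.

## 4. TWO REMAINING QUESTIONS.

**Question A.** *Can every deformation of a Calabi–Yau threefold of Picard number one contain an exceptional surface?*

By (1.4b) and (3.6), a negative answer would complete the proof of the Castelnuovo bound conjecture.

**Question B.** *On a Calabi–Yau threefold containing rational curves, is every curve attaining the bound of (1.4b) numerically a complete intersection on a surface of type 1?*

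For complete intersections in projective space and $d\gg n$, the answer is affirmative by [D-R-S2].

## BIBLIOGRAPHY

[A-F-K-P-S] Alexandrov, S., Feyzbakhsh, S., Klemm, A., Pioline, B., Schimannek, T., Quantum geometry, stability and modularity, Commun. Number Theory Phys. 18 (2024).

[B-M-T] Bayer, A., Macrì, E., Toda, Y., Bridgeland stability conditions on threefolds I, J. Algebraic Geom. 23 (2014).

[Cl] Clemens, H., Curves on generic hypersurfaces, Ann. Sci. École Norm. Sup. 19 (1986).

[dC] de Cataldo, M. A., The genus of curves on the three dimensional quadric, Nagoya Math. J. 147 (1997).

[D-R-S1] Di Gennaro, V., Rapagnetta, A., Sabatino, P., On the genus of a curve in a projective 3-fold, arXiv:2601.17852.

[D-R-S2] Di Gennaro, V., Rapagnetta, A., Sabatino, P., The genus of a curve on Calabi–Yau threefolds, arXiv:2610.25065.

[Ei] Ein, L., Subvarieties of generic complete intersections, Invent. Math. 94 (1988).

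[F-H] Fujino, O., Hashizume, K., Adjunction and inversion of adjunction, arXiv:2105.14531.

[Gi] Gieseker, D., On a theorem of Bogomolov on Chern classes of stable bundles, Amer. J. Math. 101 (1979).

[Ha] Harris, J., The genus of space curves, Math. Ann. 249 (1980).

[H-K-Q] Huang, M., Klemm, A., Quackenbush, S., Topological string theory on compact Calabi–Yau: modularity and boundary conditions, Lecture Notes in Phys. 757 (2009).

[Kl] Kleiman, S., Les théorèmes de finitude pour le foncteur de Picard, SGA 6, Exposé XIII, Springer LNM 225 (1971).

[La] Lazarsfeld, R., Positivity in Algebraic Geometry II, Springer (2004).

[Li] Liu, Z., Castelnuovo bound for curves in projective 3-folds, arXiv:2407.20161.

[L-L-P-Z] Li, C., Liu, Z., Perry, A., Zhao, X., Generalized Bogomolov–Gieseker inequalities via Frobenius, arXiv:2610.18595.

[L-R] Liu, Z., Ruan, Y., Castelnuovo bound and higher genus Gromov–Witten invariants of quintic 3-folds, arXiv:2210.13411.

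[SB] Shepherd-Barron, N., Semi-stability and reduction mod $p$, Topology 37 (1998).

[Te] Teissier, B., Cycles évanescents, sections planes et conditions de Whitney, Astérisque 7–8 (1973).
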